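\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Recognizing rep-tiles is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A rep-tile is a shape that can be cut into two or more congruent smaller copies of itself. Manifold rep-tiles have been classified topologically. We show that, in every dimension $n\geq 5$, they have no effective geometric classification: no algorithm decides whether a polycube homeomorphic to the $n$-ball is a rep-tile. The same construction shows that it is undecidable whether a single polycube tiles some box.
\end{abstract}

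\maketitle

\section{Introduction}

A compact set $X\subset\R^n$ with non-empty interior \emph{tiles} a set $Y$ if $Y$ is a union of finitely many congruent copies of $X$ with disjoint interiors. Reflected copies are allowed. If $k>1$ copies of $X$ tile a set similar to $X$, then $X$ is a \emph{rep-tile} of \emph{index} $k$. The problem of saying which shapes are rep-tiles goes back to Gardner and Golomb \cite{Gardner63}, \cite{Golomb64}. For manifolds, its topological form has been solved. Blair, Marley and Richards \cite{BMR} proved that, up to homeomorphism, the connected piecewise linear $3$-manifolds that occur as rep-tiles are the exteriors of connected graphs in $S^3$. Blair, Cahn, Kjuchukova and Schwartz \cite{BCKS} then proved that every compact smooth $n$-manifold in $\R^n$ with connected boundary is isotopic to a rep-tile, and remarked that the questions left over are geometric.

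Both papers use Golomb's observation that a polycube which tiles a box is a rep-tile \cite{Golomb66}. This condition is not necessary in dimensions three and higher, as Hochberg and Reid showed with notched cubes \cite{HR00}. So the first geometric questions are which polycubes tile a box and which are rep-tiles. We prove that neither question has an effective answer, even for polycubes with trivial topology.

\begin{theorem}\label{main}
Let $n\geq5$. From a Turing machine $M$ one can compute a polycube $P\subset\R^n$, homeomorphic to the $n$-ball, such that the following are equivalent.
\begin{enumerate}
\item $M$ halts when started on an empty tape.
\item $P$ tiles a box.
\item $P$ is a rep-tile.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $n\geq5$. For polycubes homeomorphic to the $n$-ball, being a rep-tile is undecidable, and so is tiling a box. Neither the least index of such a rep-tile, nor the least number of copies that form a box when one can be formed, is bounded by a computable function of the number of cubes.
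\end{corollary}

Undecidability in tiling begins with Wang \cite{Wang63} and Berger \cite{Berger66}. The closest earlier result is due to Yang \cite{Yang14}, who showed that it is undecidable whether a set of $19$ polyominoes tiles some rectangle. For one tile, Greenfeld and Tao \cite{GT} proved undecidability of translational tiling of $\Z^n$ with $n$ as part of the input, and Demaine and Langerman \cite{DL} recently proved that it is undecidable whether copies of one polycube fill $\R^3$. These two theorems concern tilings with no boundary. To our knowledge, Theorem \ref{main} is the first undecidability result for rep-tiles, or for tiling a box with one tile, in any dimension. It does not settle dimensions two, three and four.

The boundary is the main difficulty. Yang uses separate tiles for the border of a rectangle. Here the tile that carries the computation must also form flat walls and corners, without being able to close up into a small box. Our tile is a plate, thin in two directions and wide in the others. Its copies are forced to form cubes made of two layers of crossing plates. Each plate is one cell of a square board in its own layer, and it imposes a black and white coloring on the whole board in the other layer. Each plate must also pair off with an adjacent plate of the same color, in its own cube or in the next one. The tiling problem thereby becomes a planar problem about dominoes.

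Section \ref{defs} contains terminology and three elementary lemmas. Section \ref{Sec:boards} reduces the halting problem to the domino problem just described. Section \ref{Sec:construction} constructs $P$ and its tiling of a box, and Section \ref{Sec:converse} analyzes the ways in which $P$ can be a rep-tile.

\section{Preliminaries}\label{defs}

A \emph{cell} of $\R^n$ is a unit cube $x+[0,1]^n$ with $x\in\Z^n$. Two cells are \emph{neighbors} if they share a facet, and connectedness of sets of cells always refers to this relation. A \emph{polycube} is the union of a finite connected set of cells. A \emph{lattice isometry} is an isometry $\varphi$ preserving $\Z^n$, and $\det\varphi$ is the determinant of its linear part.

\begin{lemma}\label{lattice}
Suppose a polycube tiles a finite union $Y$ of axis-parallel boxes. Then almost every axis-parallel line meets $Y$ in segments of integer length. If $Y$ is a union of cells, then every tile is the image of the polycube under a lattice isometry.
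\end{lemma}

\begin{proof}
Remove the axis-parallel tiles from $Y$. The closure of what remains is again a finite union of axis-parallel boxes. If it is non-empty, then near its lexicographically least point $v$ it is the orthant $v+[0,\infty)^n$. Some unit cube of a remaining tile contains $v$. Its solid angle at $v$ is at least that of an orthant, so it is $v+[0,1]^n$, a contradiction. Hence all tiles are axis-parallel, which gives the first claim. For the second, repeat the argument after removing the tiles placed by lattice isometries. This time $v\in\Z^n$.
\end{proof}

A \emph{quad} is a square $x+[0,2]^2$ with $x\in(2\Z)^2$. The \emph{parity} of the cell $x+[0,1]^2$ is that of $x_1+x_2$. The next proof is Gomory's argument for the mutilated chessboard.

\begin{lemma}\label{gomory}
If two cells of opposite parity are removed from a finite connected union of quads, then the rest can be tiled by dominoes.
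\end{lemma}

\begin{proof}
Join the centers of adjacent quads by a spanning tree. Walking around the tree gives a cycle that visits every cell once. Removing the two cells leaves paths with even numbers of cells.
\end{proof}

A \emph{Wang tile} is a quadruple of colors, written (left, bottom, top, right). One color, $0$, is called blank. Given Wang tiles $\tau_1,\dots,\tau_t$, a \emph{closed patch} puts tiles on finitely many points of $\Z_{\geq0}^2$, with $\tau_1$ at the origin, subject to the following rule. If the right (top) color of a tile is not blank, then the next point to the right (above) holds a tile having that color on its left (bottom). We use the following form of Wang's simulation of Turing machines \cite{Wang63}.

\begin{lemma}\label{wang}
From $M$ one can compute Wang tiles that have a closed patch if and only if $M$ halts.
\end{lemma}

\begin{proof}
We may assume that $M$ starts in state $q_0$ at the left end of a one-way tape filled with the symbol $\square$, never leaves the tape, and has an instruction in every situation except in its halting state $q_h$. With $a$ ranging over symbols and $q$ over states, take the tiles
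\begin{gather*}
\tau_1=(0,0,\vdash,1),\quad (1,0,(q_0,\square),2),\quad (2,0,\square,2),\quad (2,0,\dashv,0),\\
(0,\vdash,\vdash,3),\quad (3,a,a,3),\quad (3,\dashv,\dashv,0),\\
(q^R,a,(q,a),3),\quad (3,a,(q,a),q^L),\\
(0,\vdash,0,4),\quad (4,a,0,4),\quad (4,(q_h,a),0,5),\quad (5,a,0,5),\quad (5,\dashv,0,0).
\end{gather*}
For an instruction that replaces $(q,a)$ by $(r,b)$, add $(3,(q,a),b,r^R)$ if it moves right and $(r^L,(q,a),b,3)$ if it moves left.

In a closed patch, the top colors of the first row spell the initial configuration between $\vdash$ and $\dashv$. If a row spells a configuration, then the row above it either spells the next configuration or has blank top colors. The latter is possible exactly in state $q_h$. A patch is finite, so $M$ halts. Conversely, a halting computation gives a closed patch once the first row is long enough.
\end{proof}

\begin{definition}
A \emph{board} is a function $e$ from the cells of $[0,L]^2$ to $\{+1,-1\}$, where $L$ is even. We call $+1$ black and $-1$ white. A \emph{placement} is a lattice isometry $\varphi$ of $\R^2$. It \emph{covers} the square $\varphi([0,L]^2)$ and gives the cell $\varphi(q)$ the color $e(q)\det\varphi$.

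An \emph{arrangement} is a finite non-empty set of placements covering distinct squares of the grid $L\Z^2$. It is \emph{matched} if the union of these squares can be tiled by monochromatic dominoes, and \emph{full} if the union is a square.

The board is \emph{rigid} if the identity is the only placement that covers one of the four quarters of $[0,L]^2$ and agrees with $e$ there.
\end{definition}

Reflecting a board reverses its colors. This matters: it prevents a board from being matched across an edge with its own mirror image.

\section{Turing machines as boards}\label{Sec:boards}

\begin{theorem}\label{board}
From $M$ one can compute a rigid board with the following properties. If $M$ halts, then there is a full matched arrangement. If there is a matched arrangement, then $M$ halts.
\end{theorem}

The computation will be written in the directions in which the placed boards point. We first describe it by local rules, then check the rules with non-crossing wires, and finally build the wires from dominoes.

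A \emph{field} assigns an arrow $E$, $N$, $W$ or $S$ to each \emph{site} in a finite non-empty subset of $\Z^2$. Fix $h\geq1$. The \emph{view} from a site $x$ with arrow $E$ is the following word. For $i\leq h$ its $i$th letter is the arrow at $x+(i,0)$. For $i>h$ its $i$th letter is the pair of arrows at $x+(i,0)$ and $x+(i,1)$. The word stops when a required site is missing. To define the view from any other site, first rotate the whole field so that the arrow there is $E$.

A \emph{list} is a finite non-empty set of non-empty words, none a prefix of another. We require that the letters in the first $h$ positions be arrows, that later letters lie in $\{E,W\}^2$, and that $N$ and $S$ occur only as last letters. A field \emph{obeys} the list if the view from every site begins with a listed word.

\begin{lemma}\label{list}
From $M$ one can compute $h$ and a list with the following properties. If $M$ halts, then some field on a square obeys the list. If any field obeys the list, then $M$ halts.
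\end{lemma}

\begin{proof}
Take $\tau_1,\dots,\tau_t$ from Lemma \ref{wang}. Let $d=2t+4$ and $h=d-1$. Encode $\tau_j$ by the word
$$c_j=E\,W^{2j+1}(EW)^{t+1-j}$$
of length $d$, and let $c_j'$ be $c_j$ without its first letter. For $u,v\in\{E,W\}^d$, let $[u,v]$ be the word of pairs $(u_i,v_i)$. The list consists of:
\begin{itemize}
\item the \emph{idle words} $E$, $WE$, $WN$ and $WS$;
\item the \emph{seed word} $W^h[W^d,c_1]$;
\item the \emph{tile words} $c_j'[u,v]$. Here $u$ must encode a tile whose left color is the right color of $\tau_j$, and $v$ must encode a tile whose bottom color is the top color of $\tau_j$. Either condition is dropped if the color in question is blank.
\end{itemize}
The seed and tile words have equal length and begin with $WW$, so no listed word is a prefix of another.

Suppose a field obeys the list. Every listed word begins with $E$ or $W$, so each arrow points at a site with the same or the opposite arrow. At a site $x$ maximizing $x_1+x_2$ the arrow is therefore $W$ or $S$, and there is no site directly behind it. After a rotation we may assume the arrow is $W$. Walk west from $x$ to the first site $y$ with arrow $E$. To the east of $y$ there are only arrows $W$ until the row ends. Thus the view from $y$ begins with the seed word.

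Put $\tau_j$ at $(a,b)\in\Z_{\geq0}^2$ whenever the field spells $c_j$ eastward from
\begin{equation}\label{position}
y+\big((a+b+1)d,\ b+1\big).
\end{equation}
The seed word puts $\tau_1$ at the origin. The view from the first site of any occurrence of $c_j$ begins with $c_j'$, and hence with a tile word for $\tau_j$. So we have a closed patch, and $M$ halts.

Conversely, take a closed patch and a large even number $R$. We define a field on $\{0,\dots,2R+1\}^2$ that is invariant under quarter turns about the center. It suffices to define it on the segment $\{1,\dots,2R+1\}\times\{0\}$ and on $Q=\{1,\dots,R\}^2$. On the segment write $EW^{2R}$, and let $y=(1,0)$. In each row of $Q$ write $(EW)^{R/2}$, and then overwrite with the codes of the tiles of the patch at the positions (\ref{position}). For large $R$ these positions, and their translates by $(2d,1)$, lie in $Q$.

The segment and the rows of $Q$ are concatenations of words $EW^i$ with $i\geq1$, and each is preceded by a vertical arrow. The rows of $Q$ are also followed by a vertical arrow. Hence the view from each $W$ begins with an idle word, and so does the view from each $E$ with $i=1$. The view from $y$ begins with the seed word. Every other $E$ starts a code, and its view begins with a tile word. By symmetry the whole field obeys the list.
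\end{proof}

A \emph{diagram} is a unit square with finitely many rational \emph{terminals} on its boundary, away from the corners. One terminal is the \emph{root}, some are \emph{caps}, and the others are the endpoints of disjoint properly embedded arcs. Given a field, center a copy of the diagram at each site, turned by the rotation $r_\sigma$ that carries $E$ to the arrow $\sigma$ at that site. The \emph{wire} from a site starts at its root and crosses into the adjacent square. Whenever it finds the endpoint of an arc, it follows the arc and crosses again. It \emph{dies} if, on crossing, it finds no square or no terminal.

\begin{lemma}\label{diagram}
From a list one can compute a diagram such that, in every field, the wire from a site ends at a cap if the view from that site begins with a listed word, and dies otherwise.
\end{lemma}

\begin{proof}
Let $U$ be the set of proper prefixes of listed words, including the empty word $\emptyset$. Order $U$ by length and then lexicographically. Choose distinct rational numbers in $(\frac12,1)$ as follows:
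\begin{itemize}
\item $y_u$ for $u\in U$, increasing in $u$;
\item $x_{u,\sigma}$ for $u\in U$ with $|u|\geq h$ and $\sigma\in\{E,W\}$, decreasing in the lexicographic order of $(u,\sigma)$;
\item $x'_v$ for $v\in U$ with $|v|>h$, increasing in $v$ and larger than all $x_{u,\sigma}$.
\end{itemize}
For each arrow $\sigma$ we draw a picture $\Delta_\sigma$ in $[0,1]^2$. Below, $u$ ranges over $U$ and $\tau$ over $\{E,W\}$. Items (b), (c) and (d) apply only when $|u|\geq h$ and $\sigma\in\{E,W\}$.
\begin{itemize}
\item[(a)] Let $|u|<h$. If $u\sigma\in U$, join $(0,y_u)$ to $(1,y_{u\sigma})$. If $u\sigma$ is listed, put a cap at $(0,y_u)$.
\item[(b)] Join $(0,y_u)$ to $(x_{u,\sigma},1)$.
\item[(c)] If $v=u(\sigma,\tau)\in U$, join $(x'_v,1)$ to $(1,y_v)$.
\item[(d)] Let $v=u(\tau,\sigma)$. If $v\in U$, join $(x_{u,\tau},0)$ to $(x'_v,0)$. If $v$ is listed, put a cap at $(x_{u,\tau},0)$.
\end{itemize}
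Put the root at $(1,y_\emptyset)$ in $\Delta_E$. The diagram is the union of the four pictures $r_\sigma^{-1}(\Delta_\sigma)$.

We check that the arcs can be drawn disjointly. Only $\Delta_E$ and $\Delta_W$ contain arcs. In each, the arcs (b) are nested around the upper left corner and the arcs (c) around the upper right corner. The arcs (a) run below both families and preserve order. The arcs (d) are nested. In the diagram, the arcs (a)--(c) of $\Delta_E$ lie in the upper half of the square and those of $\Delta_W$ in the lower half. The arcs (d) of $\Delta_E$ end on the right half of the bottom side, and those of $\Delta_W$ on the left half of the top side. No other arc ends in these two intervals. Hence no two arcs have interlaced endpoints.

The boundary points named above lie in distinct orbits under rotations of the square, since our numbers are distinct and exceed $\frac12$. So, at these points, a square with arrow $\sigma$ has exactly the terminals of $\Delta_\sigma$.

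Now follow the wire from a site with arrow $E$. Suppose that it has read the prefix $u\in U$ of the view and is entering the next square of the row at height $y_u$, as it does initially with $u=\emptyset$. If $|u|<h$, it reads the next letter by (a). Otherwise it rises by (b), meets item (d) of the square above, and returns by (c). In both cases, if the longer prefix $v$ lies in $U$, the wire leaves eastward at height $y_v$. It meets a cap if $v$ is listed, and it dies in all other cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{board}]
Apply Lemmas \ref{list} and \ref{diagram}. Let $\Gamma$ be the set of images of the terminals under all eight symmetries of the square. Draw the arcs with horizontal and vertical segments and rational vertices, and scale the diagram to $[0,L]^2$. Choose $L$ so that $\Gamma$ and the vertices of the arcs lie in $(2\Z)^2$, and so large that the pieces below touch only where indicated.

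Each point of $\Gamma$ has two \emph{gates}, namely the second quad along the boundary on either side of it. Color the following black, and everything else white:
\begin{itemize}
\item all gates;
\item for each arc, two \emph{lanes} of quads running parallel to it, one on each side, each joining the two gates on its side;
\item for each cap, the four quads just behind the boundary quads that join its two gates into a U shape;
\item two single cells of opposite parity, called \emph{spurs}, one against the inner side of each gate of the root;
\item four isolated \emph{islands}, one in the interior of each quarter of the board. These consist of a row of $3$, $4$, $5$ and $6$ quads respectively, with one more quad beside an end.
\end{itemize}
The only black cells on the boundary of the board lie in gates.

The islands have no symmetries, and for large $L$ no island is congruent to any other monochromatic component. Suppose a placement agrees with $e$ on a quarter. Then the island in that quarter is one of its monochromatic components, so the placement maps this island to itself and is the identity. Thus the board is rigid.

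Suppose $M$ halts. Take a field on a square that obeys the list, and place a rotated board at each site. We tile each monochromatic region by dominoes. Within one board, the white cells form a union of quads with the two spurs removed from the same component, so Lemma \ref{gomory} applies. Now consider a black component of the whole arrangement. If it has no spur, it is a union of quads. Otherwise it starts at a spur, runs along one side of a wire to a cap, and returns along the other side to the second spur of the same root. Pair each of these spurs with the neighboring gate cell, and apply Lemma \ref{gomory} to the rest. So the arrangement is full and matched.

Suppose there is a matched arrangement. Reflecting all of it reverses all colors and leaves it matched, so we may assume that some placements preserve orientation. These placements define a field. Since $\Gamma$ is symmetric, gates of adjacent boards face one another, and the gates of the orientation-reversing placements are white. If some wire died, the black component containing one spur of its root would consist of that spur, the gates and lanes on one side of the wire, and perhaps one more gate. This is an odd number of cells, which is impossible. So no wire dies, the field obeys the list, and $M$ halts.
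\end{proof}

\section{Boards as rep-tiles}\label{Sec:construction}

Fix $n\geq5$ and a board $e$ of side $L$. We construct a polycube $P_e$ by adding small keys to a box and cutting small sockets from it. Enforcing matching rules in this way is due to Golomb \cite{Golomb70}.

Write points of $\R^n$ as $(a,b,z,w)\in\R^2\times\R^2\times\R\times\R^{n-5}$. Let $s=100L$, and let $o$ be the cell $[0,1]^2$. The \emph{body} is the box
$$B=[0,100]^2\times[0,s]^2\times[-s/2,0]\times[0,s]^{n-5}.$$
For cells $p,q$ of $\R^2$, define the \emph{pad}
$$\Pi(p,q)=100p\times100q\times\{0\}\times[0,s]^{n-5}.$$
The top facet of $B$ is the union of the pads $\Pi(o,q)$ over the cells $q$ of the board. For lattice isometries $\alpha,\beta$ of $\R^2$, let
\begin{align*}
\langle\alpha,\beta\rangle(a,b,z,w)&=\big(100\,\alpha(a/100),\ 100\,\beta(b/100),\ z,\ w\big),\\
\omega(a,b,z,w)&=(b,a,-z,w).
\end{align*}
Then $\langle\alpha,\beta\rangle\omega=\omega\langle\beta,\alpha\rangle$. Let $\rho$ be the half turn of $\R^2$ about the midpoint $(1,\frac12)$ of the right edge of $o$.

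A \emph{chain} is a sequence of $n+2$ cells whose successive differences are
$$f_1,\dots,f_{n-1},f_n,f_n\ \text{(type I)}\qquad\text{or}\qquad f_1,\dots,f_{n-1},f_{n-1},f_n\ \text{(type II)},$$
where $f_1,\dots,f_n$ are pairwise orthogonal signed coordinate vectors. Between two chains of the same type there is exactly one order-preserving isometry. Between chains of different types there is none.

We fix two chains, in which the $f_i$ are positive coordinate vectors. The chain $\kappa$ has type I, its vector $f_1$ points in the $z$ direction, and its first cell has least vertex $(60,70,80,90,0,s/2,\dots,s/2)$. The chain $\kappa'$ has type II, its vector $f_1$ points in the $a_1$ direction, and its first cell has least vertex $(100,10,50,50,-s/4,s/2,\dots,s/2)$. So $\kappa$ stands on the pad $\Pi(o,o)$, and $\kappa'$ stands on the facet $a_1=100$ of $B$. For $\varepsilon=\pm1$, let
$$K^\varepsilon(p,q)=\{\langle\gamma,\delta\rangle\kappa\ :\ \gamma(o)=p,\ \det\gamma=\varepsilon,\ \delta(o)=q\}.$$
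This is a set of $32$ chains standing on $\Pi(p,q)$.

\begin{definition}
The polycube $P_e$ is obtained from $B$ by adding the following \emph{keys} and removing the following \emph{sockets}, where $q$ ranges over the cells of the board:
$$\text{keys: } K^{+1}(o,q)\ \text{and}\ \kappa';\qquad\text{sockets: } \omega K^{e(q)}(q,o)\ \text{and}\ \langle\rho,\mathrm{id}\rangle\kappa'.$$
\end{definition}

The keys and sockets are at distance at least $7$ from one another, and from the facets of $B$ other than the one on which they start. Add or remove their cells one at a time, in order. Each added cell meets the current polycube in exactly one facet, and each removed cell meets its boundary in exactly one facet. These moves are elementary shellings and their inverses, which preserve the homeomorphism type \cite[Chapter 3]{RS}. Hence $P_e$ is an $n$-ball.

For a tile $\langle\alpha,\beta\rangle P_e$ or $\omega\langle\alpha,\beta\rangle P_e$, we call $\alpha(o)$ its \emph{position}, $\det\alpha$ its \emph{sign}, and $\beta$ its \emph{placement}. Tiles of the first form are \emph{lower} and tiles of the second form are \emph{upper}. A lower tile with position $p$ and sign $\varepsilon$ has a pad $\Pi(p,q)$ for each cell $q$ covered by its placement. If the placement gives $q$ the color $\chi$, then on this pad the tile has
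\begin{equation}\label{pad}
\text{keys } K^{\varepsilon}(p,q)\qquad\text{and}\qquad\text{sockets } \omega K^{\chi}(q,p).
\end{equation}
Thus a tile shows its own sign and prescribes the signs of the tiles above it, while it remains free to make quarter turns in its two thin directions.

\begin{theorem}\label{box}
If $e$ has a full matched arrangement, then $P_e$ tiles a box.
\end{theorem}

\begin{proof}
We may assume the arrangement covers $[0,mL]^2$. Fix a tiling by monochromatic dominoes, and let $\chi(p)$ be the color of the cell $p$. There is exactly one lattice isometry $\alpha_p$ that has determinant $\chi(p)$, carries $o$ to $p$, and carries the right edge of $o$ to the edge that $p$ shares with its partner. For every cell $p$ and every placement $\varphi$ of the arrangement, take the tiles
$$\langle\alpha_p,\varphi\rangle P_e\qquad\text{and}\qquad\omega\langle\alpha_p,\varphi\rangle P_e.$$
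Their bodies tile $[0,ms]^4\times[-s/2,s/2]\times[0,s]^{n-5}$.

By (\ref{pad}), the lower tile at $\Pi(p,q)$ has keys $K^{\chi(p)}(p,q)$ and sockets $\omega K^{\chi(q)}(q,p)$. The upper tile there is the image under $\omega$ of the lower tile at $\Pi(q,p)$, so it has the same two sets with the roles exchanged. If $p$ and $p'$ form a domino, then $\chi(p)=\chi(p')$, and so $\alpha_{p'}=\alpha_p\rho$. Hence $\langle\alpha_p,\varphi\rangle P_e$ and $\langle\alpha_{p'},\varphi\rangle P_e$ fill each other's type II sockets, as do their images under $\omega$. The keys fill the sockets exactly, and the tiles form the box.
\end{proof}

\section{Undecidability}\label{Sec:converse}

We now show that any dissection of $P_e$ into congruent similar copies contains a matched arrangement. The sockets force the tiles to cross in two layers. Finiteness and rigidity then force the layers to form cubes that sit in a common grid.

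\begin{theorem}\label{converse}
If $e$ is rigid and $P_e$ is a rep-tile, then $e$ has a matched arrangement.
\end{theorem}

\begin{proof}
Write $P=P_e$, and fix a tiling of $\lambda P$ by copies $gP$, where $\lambda>1$. A line in the direction $f_2$ through the interior of the last cell of a key meets $P$ there in a maximal segment of length $1$. So $\lambda P$ has maximal segments of length $\lambda$ along an open set of parallel lines. By Lemma \ref{lattice}, $\lambda$ is an integer and every $g$ may be taken to be a lattice isometry.

\smallskip
\emph{Step 1. Every socket is, as a chain, a key of another tile, and the bodies of the tiles tile $\lambda P$.}

A cell in a key of $P$ has at most two neighbors in $P$, and only the last cell of the key has just one. Any other cell of $P$ has at least $n$ neighbors in $B$. At most two of these lie in sockets, since two cells of a chain with a common neighbor are two steps apart. So such a cell has at least three neighbors in $P$.

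Consider a socket of a tile $T$. Each of its cells has all but at most two of its neighbors in $T$, and therefore lies between two cells of $T$. Since $\lambda P$ is a union of cubes of the grid $\lambda\Z^n$ and $\lambda\geq2$, the socket lies in $\lambda P$. Let $T'$ be the tile containing its last cell. The only way out of the socket is through its first cell, and $T'$ is connected, so $T'$ contains the whole socket. These $n+2$ cells have at most two neighbors each in $T'$, and the last has one. Hence they form a key of $T'$, in the same order.

Two tiles with the same socket would overlap, and there are as many keys as sockets. So keys and sockets correspond bijectively. The indicator functions of the bodies therefore have the same sum as those of the tiles, almost everywhere. This proves Step 1.

\smallskip
\emph{Step 2. Contacts between tiles.}

The isometry carrying one chain to another is unique. So the type II socket of $gP$ is filled by $g\langle\rho,\mathrm{id}\rangle P$. Next, suppose a lower tile has the pad $\Pi(p,q)$, and its placement gives $q$ the color $\chi$. By (\ref{pad}), a socket on this pad is $\omega\langle\gamma,\delta\rangle\kappa$, where $\gamma(o)=q$, $\det\gamma=\chi$ and $\delta(o)=p$. A type I key of $P$ is $\langle\gamma_0,\delta_0\rangle\kappa$, where $\gamma_0(o)=o$, $\det\gamma_0=1$ and $\delta_0(o)\subset[0,L]^2$. So the socket is filled by a tile
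$$\omega\langle\gamma\gamma_0^{-1},\delta\delta_0^{-1}\rangle P.$$
This is an upper tile with position $q$ and sign $\chi$ whose placement covers $p$. Its body lies on the other side of $\Pi(p,q)$, and by Step 1 only one body can lie there. The same holds with lower and upper exchanged.

Say that two tiles \emph{cross} if they share a pad in this way. We have shown that every pad of every tile is shared with exactly one crossing tile, and that
\begin{itemize}
\item[$(*)$] when two tiles cross, the sign of each is the color given to its position by the placement of the other.
\end{itemize}
Call a class of the equivalence relation generated by crossing a \emph{block}.

\smallskip
\emph{Step 3. The bodies in a block form a cube of side $s$.}

Move the tiling so that one tile of the block is lower. By Step 2, all its tiles are lower or upper. Among the finitely many pads $\Pi(p,q)$ of the block, let $q_0$ be the lexicographically least $q$ that occurs. Choose an upper tile of the block with position $q_0$. Let $\varphi$ be its placement and let $\Sigma$ be the square that $\varphi$ covers. For each cell $p$ of $\Sigma$, let $T_p$ be the lower tile at $\Pi(p,q_0)$. By the choice of $q_0$, the placements of all the $T_p$ cover the same square $\Sigma'$, namely the one whose least cell is $q_0$.

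Fix a cell $p_0$ containing the center of $\Sigma$. For each cell $q$ of $\Sigma'$, let $U_q$ be the upper tile at $\Pi(p_0,q)$. Its placement covers $p_0$, and hence a quarter of $\Sigma$. For $p$ in this quarter, $U_q$ crosses $T_p$. By $(*)$, the placement of $U_q$ and the placement $\varphi$ both color $p$ with the sign of $T_p$. By rigidity they are equal.

So every $T_p$ crosses every $U_q$, and this accounts for all of their pads. These $2L^2$ tiles are therefore the whole block, and their bodies form the cube
$$100\Sigma\times100\Sigma'\times[-s/2,s/2]\times[0,s]^{n-5}.$$
We have also seen that the upper tiles have a common placement. By $(*)$ and rigidity, so do the lower tiles.

\smallskip
\emph{Step 4. The arrangement.}

By Steps 1 and 3, the unit cube tiles $(\lambda/s)P$. As at the start of the proof, Lemma \ref{lattice} shows that $\lambda/s$ is an integer, and then that the cubes of all blocks belong to one grid of side $s$.

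Move the tiling so that some tile has the form $\langle\alpha,\mathrm{id}\rangle P$ and its block has $\Sigma=[0,L]^2$. Let $\mathcal F$ be the set of all tiles of the form $\langle\alpha,\mathrm{id}\rangle P$. They have distinct positions, because their bodies do not overlap. By Step 3, $\mathcal F$ contains all lower tiles of each block that it meets. Hence the positions of the tiles in $\mathcal F$ fill finitely many distinct squares of the grid $L\Z^2$. Each square is covered by the common placement of the upper tiles of its block. These placements form an arrangement, in which the color of a position is the sign of its tile.

By Step 2, if $\langle\alpha,\mathrm{id}\rangle P$ is in $\mathcal F$, then so is $\langle\alpha\rho,\mathrm{id}\rangle P$. Since $\rho^2=\mathrm{id}$, this divides $\mathcal F$ into pairs. The two tiles of a pair have neighboring positions and equal signs. So the arrangement is matched.
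\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $e$ be the board given by Theorem \ref{board}, and let $P=P_e$. Theorems \ref{board} and \ref{box} show that (1) implies (2). Theorems \ref{converse} and \ref{board} show that (3) implies (1). If $P$ tiles a box, then the box has integer sides by Lemma \ref{lattice}. So $P$ tiles a cube of some integer side $\lambda>1$, and therefore tiles $\lambda P$. Thus (2) implies (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The halting problem is undecidable, which gives the first statement. For the polycubes of Theorem \ref{main}, we have seen that tilings of a box or of $\lambda P$ have integer dimensions and use only lattice isometries. A computable bound on the number of tiles would therefore reduce the halting problem to a finite search.
\end{proof}

\end{document}
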